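# New vectors for $G_2$ of a $p$-adic field and harmonic cochains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a theory of local newforms for the exceptional group $G_2(F)$, where $F$ is a finite extension of $\mathbb Q_p$ and $p$ is arbitrary. Every generic irreducible representation has a new vector, unique up to a scalar, whose level is half the Artin conductor of the seven-dimensional parameter. We compute the dimensions at all higher levels. We deduce that tempered generic representations have unique models in spaces of harmonic cochains.

## Introduction

Let $F$ be a finite extension of $\mathbb Q_p$. In [Br] Broussous realized the generic non-spherical representations of $\mathrm{PGL}(2,F)$ in spaces of harmonic cochains on a tower of graphs. His construction rests on Casselman's theorem [Ca]: in a generic representation of conductor $c$, the vectors fixed by $\Gamma_0(\mathfrak p^j)$ form a space of dimension $\max(0,j-c+1)$. To carry the construction to another group one must first find its new vectors. In this article we do so for the split group $G=G_2(F)$.

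In §1 we define compact open subgroups $K_j$, $j\ge0$, which are octonion analogues of the $\Gamma_0(\mathfrak p^j)$. For $j\geq2$ we also define a subgroup $K_j^+$ containing $K_j$ with index $q^3$. For a smooth representation $\pi$ of $G$, put
$$\pi(j)=\{v\in\pi^{K_j}\ ;\ \text{the trace of $v$ from $K_j$ to $K_j^+$ is zero}\},$$
the trace condition being omitted for $j=0,1$. If $\pi$ is irreducible, let $\phi_\pi$ be the seven-dimensional Weil–Deligne representation given by the correspondence of Gan and Savin [GS1]. Let $a(\pi)$ be its Artin conductor and $L(s,\pi)$ its $L$-function.

**Theorem A.** *Let $\pi$ be an irreducible smooth complex representation of $G$.*

*i) If $\pi$ is generic, then $a(\pi)=2c$ is even and*
$$\dim\pi(j)=\max(0,\,j-c+1)\qquad\text{for all } j\ge0 .$$

*ii) If $\pi$ is tempered and not generic, then $\pi(j)=0$ for all $j$.*

*iii) Let $\pi$ be tempered and generic, with Whittaker functional $\ell$, and let $v$ span the line $\pi(c)$. With $h$ the coroot of the highest root, we have $\ell(h(\varpi^{-c})v)\ne0$ and*
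$$\sum_{n\ge0}\ell(h(\varpi^{n-c})v)\,q^{n(3-s)}=\ell(h(\varpi^{-c})v)\,\frac{L(s,\pi)}{\zeta(2s)} .$$

The sets $G/K_j$ are the sets of edges of a tower of hypergraphs $X_j$, and we obtain the analogue of the main results of [Br].

**Theorem B.** *Let $\pi$ be irreducible and tempered, and let $j\ge1$. Then $\dim\mathrm{Hom}_G(H^1_c(X_j),\pi)$ is $1$ if $\pi$ is generic and $a(\pi)\le2j$, and is $0$ otherwise. If $\pi$ is supercuspidal, the same holds for $\dim\mathrm{Hom}_G(\pi,H^1_c(X_j))$.*

Here is an outline of the proof. We embed all the $\pi(j)$ in the space $\mathcal M$ of spherical vectors of a Fourier–Jacobi module of $\pi$. For tempered generic $\pi$, Ginzburg's zeta integral [Gi] identifies $\mathcal M$ with a polynomial ring in one variable. Its functional equation, which we establish with the Artin $\gamma$-factor, bounds the level from below. The main step is the converse: the level of a vector can be lowered whenever its first Whittaker coefficient vanishes.

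Casselman's theorem was extended to $\mathrm{GL}(n)$ in [JPSS], to $\mathrm{PGSp}(4)$ in [RS], and to unramified unitary groups in [AOY] and [At]. For $\mathrm{SO}(2n+1)$ see Gross's conjecture [Gr] and the work of Tsai [Ts] and Cheng [Ch]. We know of no earlier theory for an exceptional group.

Several of our tools come from elsewhere. Reading the level off a functional equation is the method of [JPSS] and [RS]. Fourier–Jacobi modules were applied to newforms by Atobe [At]. The Hecke algebra of §2 is a rank one case of those in [TW]. The argument of §4.3 is modelled on [MP], and the globalization in §5 follows [KLS1].

The trace condition is part of our definition of $\pi(j)$. We do not determine $\pi^{K_j^+}$, and so we make no claim on the dimension of the whole space $\pi^{K_j}$ for $j\geq 2$.

The subgroups are defined in §1. In §§2 and 3 we study the Jacobi group and the Fourier–Jacobi module. We lower the level in §4 and prove the functional equation in §5. Theorems A and B are proved in §§6 and 7.

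Our notation is as follows:

- $\mathfrak o$, $\mathfrak p=\varpi\mathfrak o$ and $\mathfrak f$ are the ring of integers, its maximal ideal and the residue field, $q=|\mathfrak f|$, and $\mathrm{val}$ is the valuation;
- $\psi$ is a character of $F$ trivial on $\mathfrak o$ and not on $\mathfrak p^{-1}$, and $\mathfrak o$ and $\mathfrak o^\times$ have volume $1$ in $F$ and $F^\times$;
- $\zeta(s)=(1-q^{-s})^{-1}$ and $Y=q^{1/2-s}$;
- $e_{\Gamma,\chi}$ is the projector on the vectors transforming by a character $\chi$ of a compact group $\Gamma$, and $e_\Gamma=e_{\Gamma,1}$.

## 1. *The tower of subgroups*

**1.1.** Fix a split maximal torus $T$, with congruence subgroups $T_i$. Fix a short root and a long root orthogonal to it. We describe a root by the pair $(n,m)$ of its values on the two coroots. The short roots are then $(\pm2,0)$, $(\pm1,\pm1)$, and the long roots are $(0,\pm2)$, $(\pm3,\pm1)$. Let $h$ be the coroot of $(0,2)$, so that $h(a)$ acts on the root group $U_{n,m}$ by $a^m$.

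Let $x_\delta$ be a Chevalley parametrization of $U_\delta$, and put $U_\delta(i)=x_\delta(\mathfrak p^i)$. We write $U_n$ and $U_n(i)$ for the families of the groups $U_{n,m}$ and $U_{n,m}(i)$, with $m$ varying. Only one numerical fact on commutators is used, and it holds for every $p$.

(1.1.1) If $\delta$ is short, $\varepsilon$ is long and $\delta+\varepsilon$ is a root, then $[x_\delta(s),x_\varepsilon(t)]$ is a product of $x_{\delta+\varepsilon}(\pm st)$, $x_{2\delta+\varepsilon}(\pm s^2t)$, and elements of $x_{3\delta+\varepsilon}(\mathbb Zs^3t)$ and $x_{3\delta+2\varepsilon}(\mathbb Zs^3t^2)$.

Let $Q=LV$ and $P=MN$ be the parabolic subgroups defined by $n\ge0$ and by $m\ge0$. The group $M$ is $\mathrm{GL}(2,F)$, with centre $h(F^\times)$. The maximal unipotent subgroup $U=NU_{2,0}$ has simple roots $(2,0)$ and $(-3,1)$. Whittaker functionals are taken for the character $\psi_U$ which is $\psi$ on both simple root groups.

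**1.2.** An integer-valued function $f$ on the roots is *concave* if $f(\delta+\varepsilon)\le f(\delta)+f(\varepsilon)$ and $f(\delta)+f(-\delta)\ge0$. Then $T_1$ and the $U_\delta(f(\delta))$ generate a compact open subgroup $K_f$. We use two standard facts ([BT], §6.4) and an obvious remark.

(1.2.1) Let $P'=M'N'$ be $P$, $Q$ or an opposite, and assume $f(\delta)+f(-\delta)\ge1$ for the roots of $N'$. Then $K_f=(K_f\cap N')(K_f\cap M')(K_f\cap\bar N')$, with the evident generators for each factor. So if $\chi$ is a character of $K_f$ and $u$ transforms by $\chi$ under $K_f\cap\bar P'$, then $e_{K_f,\chi}u=e_{K_f\cap N',\chi}u$.

(1.2.2) Let $S\subset\{(\pm2,0)\}$. Assume that $f(\delta)+f(-\delta)\ge1$ for the roots of $V$, and that $f(\delta+\varepsilon)<f(\delta)+f(\varepsilon)$ whenever $\delta+\varepsilon\in S$. Then any characters of the groups $U_\delta(f(\delta))/U_\delta(f(\delta)+1)$, $\delta\in S$, extend to a character of $K_f$ trivial on the other generators.

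(1.2.3) Let $u$ transform by $\chi$ under a compact group $\Gamma$. If $\chi(gbg^{-1})\neq\chi(b)$ for some $b\in\Gamma\cap g^{-1}\Gamma g$, then $e_{\Gamma,\chi}\,gu=0$.

**1.3.** When $f$ depends only on $n$, we write $K_f=[f_0;\,f_1,f_2,f_3;\,f_{-1},f_{-2},f_{-3}]$. Put
$$K_j=[0;\,0,0,-j;\,j,j,j]\qquad(j\ge0),$$
$$K_j^+=[0;\,0,-1,-j;\,j-1,j,j],\qquad J_j=[0;\,0,-1,1-j;\,j-1,j,j]\qquad(j\ge2).$$
These functions are concave. We have $K_0=G(\mathfrak o)$, and $K_1$ is the maximal parahoric subgroup with reductive quotient $\mathrm{SL}(3,\mathfrak f)$.

*Remark.* In Zorn's model of the split octonions, $K_j$ preserves an order with diagonal entries in $\mathfrak o$ and vector entries in $\mathfrak o\oplus\mathfrak o\oplus\mathfrak p^j$ and $\mathfrak p^j\oplus\mathfrak p^j\oplus\mathfrak o$. This analogue of an Eichler order explains the definition, but is not used below.

By (1.2.2), $J_j$ has a character $\xi$ equal to $\psi$ on $U_2(-1)$ and trivial on the other generators. Put $\pi[j]=e_{J_j,\xi}\pi$.

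(1.3.1) **Lemma.** *For $j\ge2$, the map $e_{J_j,\xi}:\pi(j)\to\pi[j]$ is bijective.*

The commutator relations show that $[1;\,0,0,1-j;\,j,j,j+1]$ is normal in $K_j^+$, with quotient $\mathrm{SL}(3,\mathfrak f)\ltimes\mathfrak f^3$. The first factor comes from the long roots and is the image of $K_j$. The second comes from $U_2(-1)$ and $U_{-1}(j-1)$.

The group $\mathrm{SL}(3,\mathfrak f)$ is transitive on the non-trivial characters of $\mathfrak f^3$, and $J_j$ is the inverse image of $\mathrm{Stab}(\xi)\ltimes\mathfrak f^3$. Finally $\pi(j)$ consists of the $\mathrm{SL}(3,\mathfrak f)$-fixed vectors with no component on the trivial character of $\mathfrak f^3$. The lemma follows. □

**1.4.** We need the following properties of $\phi_\pi$.

(1.4.1) The representation $\pi$ is tempered (resp. square-integrable) if and only if its parameter is bounded (resp. discrete). Summands of a representation induced from a discrete series, and Langlands quotients, have the parameter of the inducing datum ([GS1], Main Theorem (i)–(iii)).

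(1.4.2) The semisimplification of $\phi_\pi$ depends only on the cuspidal support of $\pi$. If this support is that of a representation $\tau$ of $M$, it is the semisimplification of $\phi_\tau\oplus\phi_\tau^\vee\oplus\det\phi_\tau\oplus\det\phi_\tau^\vee\oplus1$. For $L$, it is that of $\phi_\tau\oplus\phi_\tau^\vee\oplus\mathrm{Ad}\,\phi_\tau$ ([GS2], Prop. 2.3).

## 2. *Representations of the Jacobi group*

**2.1.** Let $\mathcal J=\mathrm{SL}(2,F)\ltimes V/U_3$, where $\mathrm{SL}(2,F)$ is generated by $U_0$. We write $n,\bar n,y,\bar y,z$ for $x_{0,2},x_{0,-2},x_{1,1},x_{1,-1},x_{2,0}$, and $w$ for the usual Weyl element. The group $z(F)$ is central, and it acts by $\psi$ in all representations considered here. By (1.1.1),
$$n(b)\bar y(t)n(-b)=\bar y(t)\,y(\pm bt)\,z(\pm bt^2),\tag{2.1.1}$$
and the same holds with barred and unbarred letters exchanged.

Put $A=n(F)y(F)$. Let $\mathcal I\subset\mathcal J(\mathfrak o)$ be the inverse image of the upper triangular Iwahori subgroup $I_0$ of $\mathrm{SL}(2,\mathfrak o)$. Put $\Theta=q^{3/2}e_{\mathcal I}h(\varpi)e_{\mathcal I}$. On $\mathcal I$-fixed vectors we have $\Theta=q^{3/2}e_{A(\mathfrak o)}h(\varpi)$.

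(2.1.2) **Lemma.** *For a smooth representation $\mathcal F$ of $\mathcal J$, the projection $\mathcal F^{\mathcal I}\to(\mathcal F_A)^{h(\mathfrak o^\times)}$ is bijective. It carries $\Theta$ to $q^{3/2}h(\varpi)$.*

By the usual proof of Jacquet's lemma it suffices to show that $\Theta$ is invertible. Consider the Hecke algebra of $\mathcal I$-bi-invariant functions with central character $\psi^{-1}$. We claim that exactly one such function, up to a scalar, is supported above each double coset $I_0\tilde wI_0$, where $\tilde w=h(\varpi^m)$ or $h(\varpi^m)w$.

The group $\mathcal I'=\tilde w\mathcal I\tilde w^{-1}$ contains $y(\mathfrak p^m)$, $\bar y(\mathfrak p^{-m})$, $n(\mathfrak p^{2m+1})$ and $\bar n(\mathfrak p^{1-2m})$. Assume $m\ge0$, and let $y(t)\bar y(t')\tilde w$ support a function.

Suppose $t'\notin\mathfrak p^{-m}$, and take $b$ of valuation $-1-2\,\mathrm{val}(t')$. Then $n(b)\in\mathcal I\cap\mathcal I'$ and $y(bt')\in\mathcal I'$. By (2.1.1) we get $\psi(\pm bt'^2)=1$ for all such $b$, which is false. So we may take $t'=0$. The same argument with $\bar n(b)$ gives $t\in\mathfrak o$. For $m<0$ exchange the roles of $y$ and $\bar y$.

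Conversely $\tilde w$ does support a function $T_{\tilde w}$, because $z(F)\cap\mathcal I\mathcal I'=z(\mathfrak o)$. This proves the claim.

If $s$ is one of the two simple affine reflections, it follows that $T_s^2=\alpha T_s+\beta$. Here $\beta\ne0$, since $T_s^2(1)$ is the square of the $L^2$-norm of $T_s$. So $T_s$ is invertible. The product of the two $T_s$, in the right order, is supported above $I_0h(\varpi)I_0$. It is therefore a non-zero multiple of $\Theta$. □

**2.2.** For $\lambda\in\mathbb C^\times$, let $I(\lambda)$ be the space of smooth functions on $\mathcal J$ such that
$$f(z(t)\,u\,h(a)\,g)=\psi(t)\,(q^{-3/2}\lambda)^{\mathrm{val}(a)}f(g),\qquad u\in A .$$

(2.2.1) **Lemma.** *i) The map $f\mapsto(f(1),f(w))$ identifies $I(\lambda)^{\mathcal I}$ with $\mathbb C^2$. The vector $f_\lambda=(1,1)$ spans $I(\lambda)^{\mathcal J(\mathfrak o)}$.*

*ii) We have $\Theta(f_1,f_2)=\big(\lambda f_1,\ \lambda^{-1}f_2+(1-q^{-1})\lambda f_1\big)$.*

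*iii) For small $\lambda$, $\displaystyle\int_Af_\lambda(wu)\,du=\frac{1-q^{-1}\lambda^2}{1-\lambda^2}$.*

An $\mathcal I$-fixed $f$ is determined by the values $f(\bar y(t))$ and $f(\bar y(t)w)$. Applying (2.1.1) with $b\in\mathfrak p$ shows that these vanish unless $t\in\mathfrak o$. This gives i).

Clearly $\Theta f(1)=\lambda f(1)$, and a change of variables gives
$$\Theta f(w)=\lambda^{-1}\int_{\mathfrak p^{-2}}\int_{\mathfrak p^{-1}}f(\bar n(b)\bar y(t)w)\,dt\,db .$$
The integral in iii) is the same double integral taken over $F^2$. The range $b\in\mathfrak o$ contributes $f(w)$. If $\mathrm{val}(b)=-i<0$, we have $\bar n(b)\in n(F)h(b^{-1})\,w\,n(b^{-1})$, and (2.1.1) gives
$$f(\bar n(b)\bar y(t)w)=(q^{-3/2}\lambda)^i\,\psi(\pm t^2/b)\,1_{\mathfrak o}(t/b)\,f(1).$$
The integral of $\psi(\pm t^2/b)$ over $\mathrm{val}(b)=-i$ equals $q^i-q^{i-1}$, $-q^{i-1}$ or $0$, according as $2\,\mathrm{val}(t)+i$ is $\ge0$, $=-1$ or $<-1$. Integrating over $t$ gives $(1-q^{-1})q^{3i/2}$ for $i$ even and $0$ for $i$ odd. Both ii) and iii) follow. □

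The projector $e_{\mathcal J(\mathfrak o)}$ sends $(f_1,f_2)$ to $\frac{f_1+qf_2}{q+1}f_\lambda$. So ii) has the following consequences.

(2.2.2) The eigenvalues of $\Theta$ on $I(\lambda)^{\mathcal I}$ are $\lambda$ and $\lambda^{-1}$. The line $\mathbb Cf_\lambda$ is $\Theta$-stable only if $\lambda^2=q$. The kernel of $e_{\mathcal J(\mathfrak o)}$ is $\Theta$-stable only if $\lambda^2=q^{-1}$. Finally $e_{\mathcal J(\mathfrak o)}\Theta f_\lambda=\frac q{q+1}(\lambda+\lambda^{-1})f_\lambda$.

## 3. *The Fourier–Jacobi module*

**3.1.** Let $\pi$ be a smooth representation of $G$. Let $\mathcal F$ be its space of coinvariants for the character of $U_2U_3$ which is $\psi$ on $U_2$ and trivial on $U_3$. This is a representation of $\mathcal J$. Write $\mathrm{pr}:\pi\to\mathcal F$ for the projection, and put $\mathcal M=\mathcal F^{\mathcal J(\mathfrak o)}$.

The map $\mathrm{pr}$ sends $\pi^{K_j}$ and $\pi[j]$ into $\mathcal M$, and it kills $\pi^{K_j^+}$. For $v\in\pi(j)$ and $j\ge2$ we have $\mathrm{pr}(v)=q^2\,\mathrm{pr}(e_{J_j,\xi}v)$. Indeed the $q^2$ characters of $\mathfrak f^3$ that equal $\psi$ on $U_2(-1)$ are conjugate under $U_3(-j)$.

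(3.1.1) **Lemma.** *Let $i\ge1$. Let $u\neq0$ transform by $\psi$ under $U_2(-1)$ and be fixed by $T_1$, $U_0(1)$, $U_1(0)$, $U_3(-i)$, $U_{-1}(i)$, $U_{-2}(i+2)$ and $U_{-3}(i+2)$. Then $\mathrm{pr}(u)\ne0$. In particular $\mathrm{pr}$ is injective on $\pi[j]$ and on $\pi(j)$ for $j\ge2$.*

These groups generate a subgroup $\Gamma$ of $J_{i+1}$, under which $u$ transforms by $\xi$. Let $g=x_{3,1}(r)x_{3,-1}(r')$ lie in $U_3(-i-1)$ but not in $U_3(-i)$. By symmetry assume $r\notin\mathfrak p^{-i}$.

For $s\in\mathfrak p^i$, the element $x_{-1,-1}(s)$ commutes with $x_{3,-1}(r')$. By (1.1.1), its commutator with $g$ is a product of $x_{2,0}(\pm rs)$ and elements of $U_1(i-1)$, $U_0(2i-1)$ and $U_3(i-2)$. So $e_{\Gamma,\xi}gu=0$ by (1.2.3).

Hence $u'=e_{U_3(-i-1)}u$ satisfies $e_{\Gamma,\xi}u'=q^{-2}u$, and is non-zero. By (1.2.1), $u'$ transforms by $\xi$ under $[1;\,0,-1,-i-1;\,i+1,i+2,i+2]$. So it satisfies the hypotheses for $i+1$. By induction $u$ has non-zero image in $\pi_{U_3}$.

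This image survives in the $U_2$-coinvariants for some character $t\mapsto\psi(at)$, and necessarily $a\in1+\mathfrak p$. Since $T_1$ fixes $u$ and permutes these characters transitively, we may take $a=1$. □

(3.1.2) **Lemma.** *Every $x\in\mathcal M$ lies in $\mathrm{pr}(\pi[j])$ for all large $j$.*

Choose a lift $u$ of $x$ fixed by $h(\mathfrak o^\times)$ and by some $T_i$, $i\geq 1$. After a projection we may assume that $U_2(-i)$ acts on $u$ by $\psi$. For $t\in T_1$ we then have $\mathrm{pr}(tu)=0$, unless the root $(2,0)$ maps $t$ into $1+\mathfrak p^i$. In that case $t\in h(\mathfrak o^\times)T_i$ and $tu=u$. So $\mathrm{pr}(e_{T_1}u)$ is a positive multiple of $x$.

For large $j$ the group $J_j\cap\bar V$ fixes $u$. Then (1.2.1) gives $\mathrm{pr}(e_{J_j,\xi}u)=e_{\mathcal J(\mathfrak o)}\mathrm{pr}(e_{T_1}u)$. □

**3.2.** Let $U'$ be generated by the root groups of $U$ other than $U_{-3,1}$. Let $E$ be the space of $(U',\psi_U)$-coinvariants of $\pi$, and $[u]$ the class of $u$ in $E$.

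Both $\mathcal F_A$ and $E$ are quotients of the coinvariants of $\pi$ for the group $U_{0,2}U_{1,1}U_{2,0}U_{3,1}$. One passes to the first by dividing by $U_{3,-1}$, and to the second by dividing by $U_{-1,1}$. By (1.1.1) these two root groups act on the common coinvariants through a Heisenberg group, with commutator $\psi(\pm rs)$. By the Stone–von Neumann theorem, the formula
$$\rho(\mathrm{pr}\,u)=\int_F[x_{3,-1}(r)u]\,dr$$
defines a map $\rho:\mathcal F\to E$ which induces an isomorphism $\mathcal F_A\simeq E$. It satisfies $\rho(h(a)x)=|a|^{-1}h(a)\rho(x)$. The same commutator shows:

(3.2.1) If $u$ is fixed by $U_{3,-1}(-i)$ and $U_{-1,1}(i)$, then $\rho(\mathrm{pr}\,u)=q^i[u]$.

Now let $\pi$ be irreducible. Let $\ell$ be its Whittaker functional, with $\ell=0$ if $\pi$ is not generic. The space $E$ is a representation of $h(F^\times)\ltimes U_{-3,1}$, the mirabolic subgroup of $\mathrm{GL}(2,F)$. So the theory of the Kirillov model applies to the map $e\mapsto(a\mapsto\ell(h(a)e))$.

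- Its kernel is $E_0=E^{U_{-3,1}}$, which embeds in the finite-dimensional space $E_{U_{-3,1}}=(\pi_N)_{U_2,\psi}$.
- If $\pi$ is generic, its image contains $C_c^\infty(F^\times)$.

For $x\in\mathcal F$, put
$$W_x(a)=\ell(h(a)\rho(x)),\qquad Z(x,s)=\int_{F^\times}W_x(a)|a|^{s-3}\,d^\times a .$$
The function $W_x$ vanishes for large $|a|$. Near $0$ it is governed by the action of $h(F^\times)$ on $E_{U_{-3,1}}$. So $Z(x,s)$ is a rational function of $Y$.

We have $Z(h(a)x,s)=|a|^{2-s}Z(x,s)$. In the domain of convergence, $Z(\cdot,s)$ therefore defines a $\mathcal J$-map
$$\mathcal F\longrightarrow I(Y^{-1}),\quad\text{sending } x\in\mathcal M\text{ to } Z(x,s)f_{Y^{-1}} .\tag{3.2.2}$$

Let $\mathcal M_j$ be the space of $x\in\mathcal M$ such that $W_x(a)=0$ for $\mathrm{val}(a)<-j$. A vector fixed by $K_j$ is fixed by $U_{-3,1}(j)$. So (3.2.1) gives
$$\mathrm{pr}(\pi^{K_j})\subset\mathcal M_j .\tag{3.2.3}$$

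## 4. *Lowering the level*

**4.1.** In this section $\pi$ is irreducible and generic, and $j\ge3$.

(4.1.1) **Proposition.** *If $a(\pi)<2j$, then $\mathrm{pr}(\pi[j])\cap\mathcal M_{j-1}\subset\mathrm{pr}(\pi[j-1])$.*

Apply (1.2.2) to the group $[0;\,0,-1,1-j;\,j-1,j-1,j]$, with $S=\{(\pm2,0)\}$. It shows that $U_{-2}(j-1)$ acts on $\pi[j]$ through its quotient by $U_{-2}(j)$. So the proposition follows from the next two lemmas.

(4.1.2) **Lemma.** *Let $u\in\pi[j]$ be fixed by $U_{-2}(j-1)$, with $\mathrm{pr}(u)\in\mathcal M_{j-1}$. Then $\mathrm{pr}(u)\in\mathrm{pr}(\pi[j-1])$.*

(4.1.3) **Lemma.** *If $U_{-2}(j-1)$ acts non-trivially on $\pi[j]$, then $a(\pi)\ge2j$.*

**4.2.** *Proof of (4.1.2).* Consider the subgroup $J'=[0;\,0,-1,2-j;\,j-2,j-1,j]$ of $J_{j-1}$, and put $u'=e_{J',\xi}u$. By (1.2.1), $u'$ is the average of the $q^2$ vectors $gu$, where $g=x_{-1,1}(s_1)x_{-1,-1}(s_2)$ and $s_1,s_2$ run over $\mathfrak p^{j-2}/\mathfrak p^{j-1}$.

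Suppose $s_2\not\equiv0$, and let $b=x_{3,1}(r)$ with $r\in\mathfrak p^{1-j}$. By (1.1.1), $g^{-1}bg$ lies in $J_j$ and $\xi(g^{-1}bg)=\psi(\pm rs_2)$. As $\mathrm{pr}$ is invariant under $b$, we get $\mathrm{pr}(gu)=0$. If $s_2\equiv 0$ and $s_1\not\equiv0$, argue likewise with $x_{3,-1}(r)$. Thus
$$\mathrm{pr}(u')=q^{-2}\,\mathrm{pr}(u).$$
It remains to show that $u'\in\pi[j-1]$.

Put $D=U_{-3,1}(j-1)$. In the function defining $J'$, raise the value at $(0,-2)$ to $1$. Then lower the value at $(-3,1)$ to $j-1$. Both new functions are concave. They define subgroups $I'\subset I''$ of $J_{j-1}$, with $I''=DI'$. So $e_Du'=e_{I'',\xi}u'$, and the vector
$$u^\sharp=u'-e_Du'$$
transforms by $\xi$ under $I'$. It is also fixed by $h(\mathfrak o^\times)$. Hence $\mathrm{pr}(u^\sharp)\in\mathcal F^{\mathcal I}$. By (3.2.1),
$$\rho(\mathrm{pr}\,u^\sharp)=q^{j-2}(1-e_D)[u']=q^{-2}(1-e_D)\,\rho(\mathrm{pr}\,u).$$

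The coinvariants of $E$ for the characters of $U_{-3,1}$ that are non-trivial on $D$ are lines. They are detected by the forms $\ell\circ h(a)$ with $\mathrm{val}(a)\le-j$. These forms vanish on $\rho(\mathrm{pr}\,u)$, since $\mathrm{pr}(u)\in\mathcal M_{j-1}$. So $\rho(\mathrm{pr}\,u)$ is fixed by $D$, and $\rho(\mathrm{pr}\,u^\sharp)=0$.

Now (2.1.2) gives $\mathrm{pr}(u^\sharp)=0$, and (3.1.1) with $i=j-2$ gives $u^\sharp=0$. So $u'$ is fixed by $D$. It is also fixed by $w$, hence by $U_{-3}(j-1)$. This group and $J'$ generate $J_{j-1}$. □

**4.3.** *Proof of (4.1.3).* Take $u\ne0$ in $\pi[j]$ on which $U_{-2}(j-1)$ acts by a character $\eta\ne1$. We first show that $u$ has non-zero image in the Jacquet module $\pi_N$. Define $g$ by the table

| $n$ | $-3$ | $-2$ | $-1$ | $0$ | $1$ | $2$ | $3$ |
|---|---|---|---|---|---|---|---|
| $g(n)$ | $j-\frac23$ | $j-1$ | $j-\frac74$ | $0$ | $-\frac13$ | $-1$ | $\frac34-j$ |

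Since $j\ge3$, we have $g(n+n')\le g(n)+g(n')$ whenever $|n+n'|\le 3$. We also have $g(n)+g(-n)>0$ for $n\ne0$, and $2g(\pm1)>g(\pm2)$. Moreover $g(\pm3)+g(\mp1)=g(\pm2)$.

For real $t>0$ put $g_t(n,m)=g(n)-mt$ and $f_t=\lceil g_t\rceil$. Call $t$ a *wall* if $g_t$ takes an integer value at a root with $m\ne0$. At a wall there are exactly two such roots, $\delta$ with $m>0$ and $\varepsilon$ with $m<0$:

| $t \bmod 1$ | $\frac14$ | $\frac13$ | $\frac23$ | $\frac34$ | $0,\ \frac12$ |
|---|---|---|---|---|---|
| $\delta$ | $(-1,1)$ | $(-3,1)$ | $(1,1)$ | $(3,1)$ | $(0,2)$ |
| $\varepsilon$ | $(3,-1)$ | $(1,-1)$ | $(-3,-1)$ | $(-1,-1)$ | $(0,-2)$ |

Off the walls $f_t$ is concave, and its values at two opposite roots have sum at least $1$. It satisfies the hypothesis of (1.2.2) with $S=\{(\pm2,0)\}$. So $\Gamma_t=K_{f_t}$ has a character $\chi$ given by $\psi$ on $U_2(-1)$ and by $\eta$ on $U_{-2}(j-1)$. For small $t$, the vector $u$ transforms by $\chi$ under $\Gamma_t$.

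The groups $\Gamma_t\cap\bar P$ decrease with $t$, while the groups $\Gamma_t\cap N$ increase and exhaust $N$. By (1.2.1), the vector $u_t=e_{\Gamma_t\cap N}u$ transforms by $\chi$ under $\Gamma_t$. When $t$ crosses a wall $t_0$, it is replaced by its average over $U_\delta(g_{t_0}(\delta))$. We claim that this average is non-zero if $u_t$ is.

Suppose first that $\delta+\varepsilon=(\pm2,0)$. Let $\mathrm{val}(s)=g_{t_0}(\delta)$ and $\mathrm{val}(r)\ge g_{t_0}(\varepsilon)$. By (1.1.1) and the subadditivity of $g_{t_0}$, the commutator of $x_\delta(s)$ and $x_\varepsilon(r)$ lies in $\Gamma_t$ for $t$ just below $t_0$. The value of $\chi$ on it is $\psi(\pm rs)$ or $\eta(\pm rs)$, which is not $1$ for suitable $r$. By (1.2.3), $e_{\Gamma_t,\chi}$ maps the average to $q^{-1}u_t$.

Suppose next that $\varepsilon=-\delta$. Then $U_\delta(g_{t_0}(\delta))$ and $U_\varepsilon(g_{t_0}(\varepsilon))$ generate a copy of $\mathrm{SL}(2,\mathfrak o)$. The vector $u_t$ is fixed by its principal congruence subgroup and by its lower unipotent subgroup. In a complex representation of $\mathrm{SL}(2,\mathfrak f)$, averaging over the upper unipotent subgroup is injective on the vectors fixed by the lower one. This proves the claim.

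So $u$ survives in $\pi_N$. Some irreducible subquotient $\tau$ of $\pi_N$ therefore contains a non-zero vector fixed by $h(\mathfrak o^\times)T_1$, on which $U_2(-1)$ and $U_{-2}(j-1)$ act by the non-trivial characters $\psi$ and $\eta$. These characters define a stratum of $M=\mathrm{GL}(2,F)$ of normalized level $j/2-1>0$. It is fundamental, being given by an antidiagonal matrix both of whose entries have the least possible valuation.

So $\tau$ has normalized level $j/2-1$ ([BH], §12) and unramified central character. Hence both slopes of $\phi_\tau$ equal $j/2-1$, and the semisimplification of $\phi_\tau$ has conductor $j$. By (1.4.2), $a(\pi)\ge2j$. □

## 5. *The functional equation*

**5.1.** Put $Z^*(x,s)=\zeta(2s)Z(x,s)$, and let $\gamma(s,\pi)$ be the Artin $\gamma$-factor of $\phi_\pi$ for $\psi$.

(5.1.1) **Theorem.** *Let $\pi$ be irreducible and generic. There is a sign $\kappa$ such that*
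$$Z^*(x,1-s)=\kappa\,\gamma(s,\pi)\,Z^*(x,s)\qquad\text{for all }x\in\mathcal M .$$

Suppose that $\pi$ is unramified, with spherical vector $v$. The Casselman–Shalika formula [CS] and (3.2.1) give $Z^*(\mathrm{pr}\,v,s)=\ell(v)L(s,\pi)$. Indeed the representation of $G_2(\mathbb C)$ of highest weight $nh$ is the space of harmonic polynomials of degree $n$ in seven variables. We shall compare the general case with this one by a global argument.

Choose a totally real field $k$ with a single place $v_0$ above $p$, such that $k_{v_0}=F$. Choose a character of $\mathbb A/k$ whose component at $v_0$ has conductor $\mathfrak o$. Conjugating by $T(\mathfrak o)$, we may assume that this component is $\psi$.

Fix a generic integrable discrete series $\Pi_\infty$ of $G_2(k\otimes\mathbb R)$. At a finite place $v_1\neq v_0$, fix a generic supercuspidal representation $\tau$ whose theta lift to $\mathrm{PGSp}(6)$ is supercuspidal. By [SW], any generic supercuspidal representation not coming from $\mathrm{PGL}(3)$ will do, for instance one of depth zero attached to the Coxeter torus (cf. [KLS2]). Call a cuspidal representation $\Pi$ of $G_2(\mathbb A)$ *good* if it is globally generic and has the components $\Pi_\infty$ and $\tau$.

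(5.1.2) **Lemma.** *i) There is a good $\Pi$ unramified at $v_0$.*

*ii) Let $b$ be an element of the Bernstein centre of $G$ which is non-zero on some generic irreducible representation. Then there is a good $\Pi$ such that $b$ is non-zero on $\Pi_{v_0}$.*

Let $f=\otimes f_\nu$ be a function on $G_2(\mathbb A)$ such that every $\int_{U(k_\nu)}f_\nu\psi_U^{-1}$ is non-zero. We may take for $f_\infty$ and $f_{v_1}$ matrix coefficients of $\Pi_\infty$ and $\tau$, the first being finite under a maximal compact subgroup ([KLS1], §4). The other $f_\nu$ are compactly supported, and almost all are characteristic functions of $G_2(\mathfrak o_\nu)$. The series $P_f(g)=\sum_{\gamma\in G_2(k)}f(\gamma g)$ converges absolutely and locally uniformly to a cusp form (*loc. cit.*).

At one further unramified place $v_2$, replace $f_{v_2}$ by the characteristic function of $K(i)U(\mathfrak o_{v_2})$, where $K(i)$ is the $i$-th principal congruence subgroup. As $i\to\infty$ only the terms $\gamma\in U(k)$ survive. By dominated convergence the Whittaker coefficient of $P_f$ tends to a non-zero limit. So for large $i$, the form $P_f$ has a non-zero component in some good $\Pi$.

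For i), take $f_{v_0}=1_{K_0}$. For ii), note that $b$ does not kill $c\text{-ind}_U^G\psi_U$, since every generic irreducible representation is a quotient of it. So we may take $f_{v_0}$ of the form $bf'_{v_0}$, and then $P_f=bP_{f'}$. □

**5.2.** Let $\Pi$ be good. Its theta lift to $\mathrm{PGSp}(6)$ is non-zero and globally generic [GRS], and it is cuspidal because of $\tau$. At finite places it is given by the local lifts, by Howe duality [GS3]. Restrict it to $\mathrm{Sp}(6)$ and transfer it to $\mathrm{GL}(7)$ by [CKPS] and [Ar]. We obtain a self-dual isobaric representation whose parameter at each finite place $\nu$ is $\phi_{\Pi_\nu}$ ([GS1], Main Theorem (iv); compare §3.4 there).

For a large finite set $S$ of places we therefore have
$$L^S(s,\Pi)=\prod_{\nu\in S}\gamma_\nu(s)\cdot L^S(1-s,\Pi).\tag{5.2.1}$$
Here $\gamma_\nu(s)=\gamma(s,\Pi_\nu)$ for finite $\nu$. At a real place, $\gamma_\nu$ is the $\gamma$-factor of a self-dual parameter of dimension $7$.

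We now recall Ginzburg's integral [Gi]. Let $f_s=\otimes f_{\nu,s}$ be a section of the adelic principal series of $\mathcal J$, with central character $\psi^{-1}$ and local parameters $\lambda=q_\nu^{1/2-s}$. Its Eisenstein series is a finite sum of products of a theta series and an Eisenstein series on the metaplectic group. It is unchanged when $f_s$ is replaced by the section $g\mapsto\int_{A(\mathbb A)}f_s(wug)\,du$, whose parameter is $1-s$.

Integrate this series over $\mathcal J(k)\backslash\mathcal J(\mathbb A)$ against the constant term along $U_3$ of a form in $\Pi$. The result is meromorphic in $s$. For large $\mathrm{Re}(s)$ it unfolds to the product of the integrals
$$Z_\nu(s)=\int_{A(k_\nu)z(k_\nu)\backslash\mathcal J(k_\nu)}\int_{k_\nu}W_\nu(x_{3,-1}(r)g)\,f_{\nu,s}(g)\,dr\,dg ,$$
where $W_\nu$ is a Whittaker function. The data can be chosen so that no $Z_\nu$ is identically zero. At finite places $Z_\nu$ is rational in $q_\nu^{-s}$. Let $\tilde Z_\nu$ be the same integral for the intertwined local section.

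At $v_0$ take the spherical section, and the Whittaker function of a lift of $x\in\mathcal M$. Then $Z_{v_0}(s)=Z(x,s)$. By (2.2.1)(iii),
$$\tilde Z_{v_0}(s)=\frac{\zeta(2s-1)}{\zeta(2s)}Z(x,1-s).$$
The same formulas hold outside $S$, where $Z_\nu=L(s,\Pi_\nu)/\zeta_\nu(2s)$. Combine the functional equation of the Eisenstein series with (5.2.1) and with that of $\zeta_k(2s-1)$. With $\pi=\Pi_{v_0}$ we obtain
$$Z^*(x,1-s)=D_\Pi(s)\,\gamma(s,\pi)\,Z^*(x,s),\qquad D_\Pi(s)=\prod_{\nu\in S,\ \nu\ne v_0}\frac{Z_\nu(s)\,\gamma_\nu(s)}{\tilde Z_\nu(s)\,\gamma(2s-1,1_\nu)} .$$
The archimedean parts of the numerator and denominator continue meromorphically, since all the other factors of the global identity do.

If $Z(\cdot,s)$ is identically zero on $\mathcal M$, there is nothing to prove. Otherwise $D_\Pi$ is a non-zero rational function of $p^{-s}$. Take a good $\Pi'$ unramified at $v_0$, and use the same archimedean data for it. The unramified formula of 5.1 gives $D_{\Pi'}=1$.

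In the quotient $D_\Pi=D_\Pi/D_{\Pi'}$ the archimedean integrals cancel. So $D_\Pi=R\cdot\Delta$, where $R$ is a product of rational functions of the $l^{-s}$, for primes $l\ne p$, and $\Delta$ is the quotient of the archimedean $\gamma$-factors of $\Pi$ and $\Pi'$. These belong to self-dual parameters of the same dimension. By Stirling's formula, $\Delta$ has a finite non-zero limit as $\mathrm{Im}(s)\to+\infty$ on any vertical line.

On a line far to the right, $D_\Pi/R$ is almost periodic, so it is constant. The functions $l^{-s}$, $l$ prime, are algebraically independent. Hence $D_\Pi$ is a constant $\kappa$. Since $\gamma(s,\pi)\gamma(1-s,\pi)=1$, we have $\kappa^2=1$. This proves (5.1.1) for the components of good representations.

**5.3.** Let $\pi$ now be any generic irreducible representation. Embed it in a member of a family $I_\chi$ induced from the unramified twists of a supercuspidal representation of a Levi subgroup. Let $B$ be the ring of regular functions of $\chi$, and $I_B$ the universal member of the family. The Whittaker coinvariants of $I_B$ are free of rank one over $B$, and the resulting functional on $I_\chi$ is non-zero on $\pi$.

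The constructions of §3 apply to $I_B$ and commute with specialization. The Jacquet module of $I_B$ is admissible over $B$. So for $x\in\mathcal M(I_B)$ the function $Z(x,s)$ is an element of $B[Y^{\pm1}]$ divided by a polynomial in $Y$ with constant term $1$. By (1.4.2), $\gamma(s,I_\chi)$ is also rational in $(\chi,Y)$ and specializes at every $\chi$.

The representation $I_\chi$ is irreducible on a dense Zariski open set. By (5.1.2)(ii), the $\chi$ for which $I_\chi$ is irreducible and is a component of a good representation are Zariski dense. So one of the two signs $\kappa$ occurs on a Zariski dense set. The identity of (5.1.1) then holds over $B$, hence for every $I_\chi$, hence for $\pi$. □

## 6. *The new vector*

**6.1.** Let $\pi$ be irreducible and tempered. The modulus of $P$ at $h(a)$ is $|a|^6$. By Casselman's criterion, the eigenvalues of $h(\varpi)$ on $\pi_N$ have absolute value at most $q^{-3}$. So $Z(x,s)$ converges for $\mathrm{Re}(s)>0$.

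(6.1.1) **Proposition.** *i) The map $x\mapsto Z(x,s)$ is injective on $\mathcal M$. In particular $\mathcal M=0$ if $\pi$ is not generic.*

*ii) If $\pi$ is generic, then $a(\pi)=2c$ is even, and $x\mapsto P_x=Z^*(x,s)/L(s,\pi)$ is a bijection from $\mathcal M$ onto $Y^{-c}\,\mathbb C[Y+Y^{-1}]$. In particular $\dim\mathcal M_j=\max(0,j-c+1)$.*

Suppose that $x\ne0$ and $Z(x,s)\equiv0$. Let $\sigma\subset\mathcal F$ be the subrepresentation generated by $x$. By (3.2.2), $Z(\cdot,s)$ vanishes on $\sigma$. So by (2.1.2), $\rho$ embeds $\sigma^{\mathcal I}$ in the finite-dimensional space $E_0$, and it carries $\Theta$ to $q^{5/2}h(\varpi)$. All eigenvalues of $\Theta$ on $\sigma^{\mathcal I}$ thus have absolute value at most $q^{-1/2}$.

Let $\lambda$ be one of them. Frobenius reciprocity gives a non-zero map $\sigma\to I(\lambda)$, which sends $x$ to a non-zero multiple of $f_\lambda$. By (2.2.2), either $\lambda^2=q$, or $\lambda^{-1}$ is also an eigenvalue on $\sigma^{\mathcal I}$. Both are impossible. This proves i).

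Let $\pi$ be generic. By (5.1.1) there is a constant $\kappa'$ such that
$$P_x(Y^{-1})=\kappa'\,Y^{a(\pi)}P_x(Y)\qquad\text{for all }x\in\mathcal M .\tag{6.1.2}$$
The function $P_x$ has no pole for $\mathrm{Re}(s)>0$. By (6.1.2) it is a Laurent polynomial. By (2.2.2) and (3.2.2), the operator $e_{\mathcal J(\mathfrak o)}\Theta$ multiplies $P_x$ by a non-zero multiple of $Y+Y^{-1}$. So the $P_x$ form a $\mathbb C[Y+Y^{-1}]$-submodule of $\mathbb C[Y^{\pm1}]$. By (6.1.2) it has rank at most one, so it has a generator $P_0$.

We claim that $P_0$ has no zero in $\mathbb C^\times$. By (6.1.2) we need only consider $\mathrm{Re}(s)\ge1/2$. There $L(s,\pi)$ is finite, by (1.4.1). The form $Z(\cdot,s)$ is non-zero on $\mathcal F^{\mathcal I}$, because $W_x$ can be the characteristic function of $\mathfrak o^\times$. So the image of $\mathcal F^{\mathcal I}$ in $I(Y^{-1})^{\mathcal I}$ is non-zero and $\Theta$-stable.

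Since $|Y^{-1}|\ge1$, (2.2.2) shows that this image is not killed by $e_{\mathcal J(\mathfrak o)}$. Hence $Z(x,s)\ne0$ for some $x\in\mathcal M$, which proves the claim.

So $P_0$ is a monomial, and (6.1.2) forces its degree to be $-a(\pi)/2$. Finally $x\in\mathcal M_j$ if and only if $P_x$ has order at least $-j$ at $Y=0$. □

**6.2.** *Proof of Theorem A for tempered $\pi$.* We first check that $\mathrm{pr}:\pi(j)\to\mathcal M_j$ is injective for all $j$. For $j\ge2$ this is (3.1.1).

Let $v\in\pi^{K_1}$ with $\mathrm{pr}(v)=0$. By (1.2.1), the vector $e_{U_2(-1),\psi}v$ lies in $\pi[2]$. It has the same image as $v$, so it is zero. As $v$ is fixed by $T(\mathfrak o)$, it follows that $v$ is fixed by $U_2(-1)$. But this group and the maximal parahoric subgroup $K_1$ generate $G$. So $v=0$.

If $v\in\pi^{K_0}$ is non-zero, then $\pi$ is the spherical summand of a unitary unramified principal series. By [CS] we have $\ell(v)\ne0$, so $\mathrm{pr}(v)\ne0$.

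With (6.1.1), this proves part ii) of the theorem, and it proves that $\pi(j)=0$ for generic $\pi$ and $j<c$.

Let $\pi$ be generic, $j\ge\max(c,2)$ and $x\in\mathcal M_j$. By (3.1.2), $x\in\mathrm{pr}(\pi[i])$ for some $i\ge j$. If $i>j$, then $i\ge3$, $a(\pi)<2i$ and $x\in\mathcal M_{i-1}$. So (4.1.1) lets us replace $i$ by $i-1$. Thus $\mathrm{pr}(\pi(j))=\mathcal M_j$, and (6.1.1) gives the dimension.

There remains the case $c\le j\le1$. A non-trivial element of finite order in $G_2(\mathbb C)$ fixes a subspace of dimension at most $3$ in $\mathbb C^7$. So inertia acts trivially in $\phi_\pi$, and the monodromy is zero or minimal nilpotent. Such a parameter is not discrete. By (1.4.1), $\pi$ is a summand of a representation induced from an unramified character of $T$ (if $c=0$), or from an unramified twist of the Steinberg representation of $M$ (if $c=1$). The other summands are tempered and not generic, so they contribute nothing.

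The Weyl group of $K_1$ has index $2$ in that of $G$, and does not contain the reflection of $M$. So the spaces of $K_0$-fixed and $K_1$-fixed vectors have dimensions $1$ and $2$ in the first case, and $0$ and $1$ in the second. This is the required formula. In all cases we have proved that
$$\mathrm{pr}:\pi(j)\longrightarrow\mathcal M_j\ \text{ is bijective.}\tag{6.2.1}$$

If $v$ spans $\pi(c)$, then $P_{\mathrm{pr}(v)}$ is a non-zero multiple of $Y^{-c}$. By (3.2.1) we have $W_{\mathrm{pr}(v)}(a)=q^c\,\ell(h(a)v)$. This gives part iii).

**6.3.** *End of the proof.* Let $\pi$ be generic and not tempered. By the standard module theorem [HM], [HO], it is the full induced representation of an unramified twist of a tempered representation $\tau_0$ of a Levi subgroup. As a representation of any compact subgroup, $\pi$ is isomorphic to the representation $\pi_0$ induced from $\tau_0$.

Now $\pi_0$ is a direct sum of tempered representations, exactly one of which is generic. By (1.4.1) this summand has conductor $a(\pi)$. So part i) for $\pi$ follows from parts i) and ii) for the summands of $\pi_0$. □

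## 7. *Harmonic cochains*

**7.1.** For $j\ge1$, let $X_j$ be the hypergraph whose set of edges is $G/K_j$ and whose set of vertices is $G/K_{j-1}\sqcup G/K_j^+$. The second part is omitted for $j=1$. A vertex is incident to an edge when the two cosets meet.

The coboundary of a function on the vertices is obtained by summing it over the vertices of each edge. Let $H^1_c(X_j)$ be the cokernel of the coboundary on finitely supported functions. Its dual is the space of *harmonic cochains*, that is, of functions on the edges whose sum around every vertex is zero.

Let $\pi$ be irreducible, with contragredient $\tilde\pi$. A vector $v\in\pi^{K_j}$ defines a $G$-map sending $\tilde v\in\tilde\pi$ to the cochain $gK_j\mapsto\tilde v(gv)$. These cochains are harmonic if and only if $v\in\pi(j)$ and $e_{K_{j-1}}v=0$. By Frobenius reciprocity,
$$\mathrm{Hom}_G(H^1_c(X_j),\pi)\simeq\{v\in\pi(j)\ ;\ e_{K_{j-1}}v=0\}.\tag{7.1.1}$$

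(7.1.2) **Lemma.** *For $v\in\pi^{K_{j-1}}$ we have $\mathrm{pr}(e_{K_j}v)=\dfrac{q^2}{q^2+q+1}\,\mathrm{pr}(v)$.*

The set $K_j/(K_j\cap K_{j-1})$ is the projective plane over $\mathfrak f$. The $q^2$ points of the open cell are represented by elements of $U_3(-j)$, and each contributes $\mathrm{pr}(v)$.

The other points are represented by elements of $\mathrm{SL}(2,\mathfrak o)s$, where $s\in K_j$ is the reflection in the root $\theta=(3,1)$. We have $sv=\theta^\vee(\varpi^{-1})v$. This vector is fixed by $U_2(-1)$, so these points contribute $0$. □

**7.2.** *Proof of Theorem B.* As $\pi$ is unitary, the right-hand side of (7.1.1) is the orthogonal complement of $\pi^{K_j^+}+e_{K_j}\pi^{K_{j-1}}$ in $\pi^{K_j}$. By (6.2.1) and (7.1.2) it is isomorphic to $\mathcal M_j/\mathcal M_{j-1}$. By (6.1.1), this space has dimension $1$ if $\pi$ is generic and $j\ge c$, and is zero otherwise.

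If $\pi$ is supercuspidal, the $\pi$-isotypic part of any smooth representation is a direct summand. This gives the last assertion. In that case matrix coefficients have compact support, so the harmonic model consists of cochains with finite support. □
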